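\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[T1]{fontenc}
\usepackage[text={6in,8.6in},centering]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\fl}{(-\Delta)^s}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dx}{\,{\rm d}x}
\newcommand{\dy}{\,{\rm d}y}
\newcommand{\dtau}{\,{\rm d}\tau}

\begin{document}

\title[Sharp convergence rates for fractional nonlinear diffusion]{Sharp convergence rates for the fractional \\ porous medium and fast diffusion equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

{\scriptsize
\noindent{\bf Abstract}. Nonnegative solutions of $u_t+\fl u^m=0$ in $\R^d$ with finite mass approach the Barenblatt solution $u_*$ when $m>(d-2s)_+/d$. The known proof is by compactness and gives no rate. We prove a rate, uniformly in relative error, for all $d\ge1$, all $s\in(0,1)$, all such $m\neq1$ and all bounded data that decay at least like the Barenblatt profile. For $m>d/(d+2s)$ we find the exact rate of \emph{every} centred, bounded, compactly supported datum. Both $\|u-u_*\|_1$ and $\|u/u_*-1\|_\infty$ are comparable to $t^{-1}$ if $m<1+2(1-s)/d$, to $t^{-1}\log t$ at this exponent, and to $t^{-2/(d(m-1)+2s)}$ above it. The proofs use comparison principles for potentials and need no entropy, no spectral analysis and no formula for the profile.
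\par}

\section{Introduction}

This paper deals with the large-time behaviour of solutions to the Cauchy problem
\begin{equation}\label{eq}
\begin{cases}
u_t=-\fl u^m & \text{in } \R^d\times\R^+ \, ,\\
u=u_0 & \text{on } \R^d\times\{0\} \, ,
\end{cases}
\end{equation}
where $d\ge1$, $s\in(0,1)$ and $u_0$ is nonnegative, bounded and integrable. Our standing assumption on the exponent is
\begin{equation}\label{H}\tag{H}
m>m_c:=\frac{(d-2s)_+}{d}\,,\qquad m\neq1\,.
\end{equation}
It covers the \emph{fractional porous medium equation} ($m>1$) and the supercritical range of the \emph{fractional fast diffusion equation} ($m<1$). As usual,
\[
\fl\varphi(x)=c_{d,s}\ \mathrm{p.v.}\int_{\R^d}\frac{\varphi(x)-\varphi(y)}{|x-y|^{d+2s}}\dy\,.
\]

Problem \eqref{eq} is well posed. Energy solutions were constructed in \cite{PQRV} and shown to be classical in \cite{VPQR}. Uniqueness of bounded very weak solutions was proved in \cite{TJJ} under an integrability condition. Grillo, Muratori and Punzo \cite{GMP} removed that condition for locally Lipschitz nonlinearities, hence for $m>1$; for $m<1$ see \cite{RC,BPQ}. By \emph{the solution} we mean the one of \cite{PQRV}.

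The next question is what this solution looks like. By scaling we may assume that $u_0$ has unit mass. V\'azquez \cite{V} proved that there is a unique solution with datum $\delta_0$, the \emph{Barenblatt solution}
\[
u_*(x,t)=t^{-d\beta}F(xt^{-\beta})\,,\qquad \beta:=\frac1{d(m-1)+2s}\,,
\]
and that
\begin{equation}\label{conv}
\|u(t)-u_*(t)\|_1+t^{d\beta}\|u(t)-u_*(t)\|_\infty\to0\qquad\text{as } t\to\infty\,.
\end{equation}
See \cite{PQR,GMP2} for rough kernels and weights, and \cite{BV} for pointwise bounds. The proof of \eqref{conv} is a compactness argument. To the best of our knowledge, no rate in \eqref{conv}, optimal or not, was known for any $m\neq1$. Rates are available on bounded domains \cite{BSV}, where the limit is of a different kind, and in dimension one for the model with fractional pressure \cite{CHSV}.

In the \emph{local} case $s=1$ the rates are the subject of a large theory, based on entropy methods \cite{CT,O,DD,BBDGV} and on the spectrum of the linearized operator \cite{DKM}. These tools use the explicit form of the profile and a gradient flow structure in self-similar variables. For \eqref{eq} no such structure is known, and $F$ is not explicit apart from special exponents \cite{Hu}. Closer to us are the papers of Carrillo--V\'azquez \cite{CV} and Kim--McCann \cite{KM} on local fast diffusion. They obtain the rate $1/t$ by comparison with time translates of the Barenblatt solution, using mass distributions in \cite{CV} and Newtonian potentials in \cite{KM}. This requires radial symmetry, or restrictions on $m$ or on the moments of the datum.

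We prove a rate for \eqref{eq} in the whole range \eqref{H}, uniformly in relative error. For compactly supported data and $m>d/(d+2s)$ we also prove the matching lower bound, for each single datum.

\subsection{Convergence results}

Set
\[
m_1:=\frac d{d+2s}\,,\qquad m_2:=1+\frac{2(1-s)}d\,,\qquad
\kappa:=\begin{cases}2s&\text{if } m\ge m_1\,,\\ \frac{2s}{1-m}-d&\text{if } m<m_1\,.\end{cases}
\]
Then $(2s-d)_+<\kappa\le2s$, and $m=m_2$ means $2\beta=1$. For $m\ne m_1$ the profile $F$ decays exactly like $|x|^{-d-\kappa}$, see \cite{V}.

\begin{defi}
A datum $u_0$ is \emph{admissible} if $\int u_0\dx=1$ and $0\le u_0\le A(1+|x|)^{-d-\kappa}$ for some $A>0$. It is \emph{centred} if $\int x\,u_0\dx=0$. For $R>0$ we put
\[
\omega_0(R):=\frac1{R^2}\int_{B_R}|y|^2u_0\dy+\frac1R\left|\int_{B_R}y\,u_0\dy\right|+\frac1{R^{\kappa}}\operatorname*{ess\,sup}_{|y|>R}|y|^{d+\kappa}u_0(y)\,.
\]
\end{defi}

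The number $\omega_0(R)$ measures the distance of $u_0$ from $\delta_0$ at scale $R$. It tends to zero as $R\to\infty$ for every admissible datum. Our main results are the following.

\begin{thm}[Rate in relative error]\label{upper}
Assume \eqref{H} and let $u_0$ be admissible. Let $\omega:[1,\infty)\to(0,\infty)$ be continuous, nonincreasing and vanishing at infinity, with $\omega_0(t^\beta)\le\omega(t)$. Then there is $C>0$ such that, for all large $t$,
\[
\left\|\frac{u(t)}{u_*(t)}-1\right\|_\infty\le C\,\eps(t)\,,\qquad\text{where}\quad \eps(t):=\frac1t\left(1+\int_1^t\omega\dtau\right).
\]
\end{thm}

\begin{thm}[Exact rate]\label{exact}
Let $m>m_1$, $m\ne1$, and let $u_0$ be admissible, centred and compactly supported. Then there are $c,C>0$ such that, for all large $t$,
\[
c\,e(t)\le\|u(t)-u_*(t)\|_1\le\left\|\frac{u(t)}{u_*(t)}-1\right\|_\infty\le C\,e(t)\,,\qquad
e(t):=\begin{cases}t^{-1}&\text{if } m<m_2\,,\\ t^{-1}\log t&\text{if } m=m_2\,,\\ t^{-2\beta}&\text{if } m>m_2\,.\end{cases}
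\]
\end{thm}

The linear case must be excluded. For $m=1$ the solution is $u_*(t)*u_0$, and Taylor's formula gives the faster rate $t^{-1/s}$ for the same data.

\begin{cor}\label{cor}
Assume \eqref{H} and let $u_0$ be admissible.
\begin{enumerate}[(i)]
\item Let $m<1$, and let $u_0$ be centred in case $\kappa>1$. Then $\|u(t)/u_*(t)-1\|_\infty=O(1/t)$. For $m\neq m_1$ this is optimal in the class of such data, even for the $L^1$ norm.
\item If $u_0$ has compact support, then $\|u(t)/u_*(t)-1\|_\infty=O(t^{-\min\{1,\beta\}})$. If moreover $\beta<1$ and $u_0$ is not centred, then $\|u(t)-u_*(t)\|_1\ge c\,t^{-\beta}$ for large $t$.
\end{enumerate}
\end{cor}

The key step is an estimate for potentials. Let $G$ be the fundamental solution of $\fl$, that is, a multiple of $|x|^{2s-d}$, or of $\log|x|$ if $d=2s$. Fix $\chi\in C_c^\infty(B_3)$ with $0\le\chi\le1$ and $\chi=1$ on $B_2$. Define
\begin{equation}\label{defs}
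\begin{gathered}
w:=\int_0^tu^m\dtau\,,\qquad w_*:=\int_0^tu_*^m\dtau\,,\qquad U:=G*u_0-w\,,\qquad U_*:=G-w_*\,,\\
Z_0:=G*u_0-G\,,\qquad P(x,t):=\big(1-\chi(xt^{-\beta})\big)Z_0(x)\,,\qquad V:=U_*+P\,.
\end{gathered}
\end{equation}

\begin{pro}[Estimate for the potential]\label{pot}
Under the assumptions of Theorem \ref{upper}, there is $C>0$ such that $|U-V|\le C\,t\,\eps(t)\,u_*^m$ in $\R^d$ for all large $t$.
\end{pro}

\subsection{The strategy of proof}

The potential $U$ solves $U_t+(\fl U)^m=0$. This equation obeys a comparison principle, which has been used for uniqueness since Pierre \cite{P}. Following \cite{KM}, one would like to trap $U$ between two time translates of $U_*$. In general this is impossible. Two such translates differ by a quantity of order $u_*^m$, while $U-U_*$ behaves at infinity like $Z_0$, which may be much larger. Since Newton's theorem fails for $s<1$, this happens even for radial data with compact support.

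Our remedy is to keep the far field $Z_0$ in the barrier, and to cut it off only at the scale $t^\beta$. The resulting function $V$ solves the equation up to a relative error $\omega(t)$. A change of the \emph{speed of time} by the factor $1\mp C\omega$ absorbs this error, and the accumulated time lag is $t\eps(t)$. This proves Proposition \ref{pot}, in Section \ref{sec:comp}.

In Subsection \ref{sec:up} we pass from $U$ to $u$ with no loss in the rate. We use a touching argument in which the nonlocal term is bounded from below at a suitable scale, in the spirit of the nonlinear maximum principle of Constantin and Vicol \cite{CVi}. The lower bound, in Subsection \ref{sec:low}, comes from Jensen's inequality. The function $U_*(t)*u_0$ is a strict subsolution if $m>1$ and a strict supersolution if $m<1$, and we convert the defect into a time lag of definite sign. Two technical lemmas are proved in Appendix \ref{app}.

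\section{Preliminaries: profiles and potentials}

From now on \eqref{H} holds and $u_0$ is admissible. The constants $c,C>0$ never depend on $x$ and $t$, and $f\asymp g$ means $cg\le f\le Cg$. We often use the identities
\[
1-md\beta=(2s-d)\beta\,,\qquad 1-d(m-1)\beta=2s\beta\,.
\]
Let $\LL:=L^1\big(\R^d;(1+|x|)^{-d-2s}\dx\big)$. Besides \eqref{conv}, we rely on the following known facts.

\begin{enumerate}[(K1)]
\item \cite{PQRV,VPQR} Solutions conserve mass and depend monotonically on the datum, and the $L^1$ distance between two of them does not increase. A solution of unit mass is positive and smooth for $t>0$, and $\|u(t)\|_\infty\le Ct^{-d\beta}$. The function $t\mapsto t^{1/(m-1)}u(x,t)$ is nondecreasing if $m>1$ and nonincreasing if $m<1$ (the B\'enilan--Crandall estimate \cite{BC}). These properties pass to $u_*$.
\item \cite{V} The profile $F$ is bounded, positive and radially nonincreasing. If $m\neq m_1$, then $F\asymp(1+|x|)^{-d-\kappa}$.
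\item \cite{FR} If $h\in\LL$ and $\fl h\in L^\infty(\R^d)$, then for all $R>0$ and $0<\gamma<\min\{1,2s\}$
\[
\|h\|_{C^\gamma(B_R)}\le C_{R,\gamma}\big(\|\fl h\|_\infty+\|h\|_{\LL}\big)\,.
\]
\end{enumerate}

The next lemma contains all the further information on $u_*$ that we need. It is proved in Appendix \ref{app1}. Put $\ell(x,t):=t^\beta+|x|$.

\begin{lem}\label{profile}
For all $x\in\R^d$ and $t,r>0$ we have
\begin{gather}
t\,|\partial_tu_*|+\ell\,|\nabla u_*|\le C u_*\,,\label{pa}\\
t\,u_*^{m-1}\le C\ell^{2s}\,,\qquad F(x)\ge c\,(1+|x|)^{-d-\kappa}\,,\label{pb}\\
\int_{\R^d}\frac{u_*^m(y,t)}{(r+|x-y|)^{d+2s}}\dy\le C\left(\frac{u_*^m(x,t)}{r^{2s}}+\frac{u_*(x,t)}t\right).\label{pc}
\end{gather}
In particular, $u_*(y,\tau)\asymp u_*(x,t)$ when $|y-x|\le\ell(x,t)/2$ and $\tau\asymp t$.
\end{lem}

We now check that the functions in \eqref{defs} make sense. We have
\begin{equation}\label{GL}
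\|G(\cdot-y)\|_\LL\le C(1+|y|)^{(2s-d)_+}\log(2+|y|)\,,
\end{equation}
and $\kappa>(2s-d)_+$, so that $G*u_0\in\LL$. By (K1), every solution of unit mass, including $u_*$, satisfies
\begin{equation}\label{mL}
\|u^m(t)\|_\LL\le C\,t^{-d\beta(m-1)_+}\,,
\end{equation}
which is integrable at $t=0$. Integrating the equation in time we get
\[
\fl U=u\,,\quad \partial_tU=-u^m\,,\qquad \fl U_*=u_*\,,\quad \partial_tU_*=-u_*^m\,.
\]
By (K3), $U$ is continuous for $t\ge0$ and $U_*$ is continuous for $t>0$.

By \eqref{pb}, $u_0\le A'F$ for some $A'$. Hence $u(x,t)\le A'u_*(x,1+A'^{\,m-1}t)$ by comparison. Moreover $u_*\le C|x|^{-d}$, since $u_*$ is radially nonincreasing with unit mass. Therefore $w$ and $w_*$ vanish as $|x|\to\infty$, uniformly on bounded time intervals. The same is then true of
\begin{equation}\label{diff}
U(x,t)-V(x,\theta)=w_*(x,\theta)-w(x,t)+\chi(x\theta^{-\beta})Z_0(x)\,.
\end{equation}

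For $\lambda\ge1$ let $u^\lambda(x,t):=\lambda^du(\lambda x,\lambda^{1/\beta}t)$. This is again a solution with an admissible datum, and a superscript $\lambda$ marks the objects built from it. Each term on the right of \eqref{diff} is transformed by the rule $f^\lambda(x,t)=\lambda^{d-2s}f(\lambda x,\lambda^{1/\beta}t)$, also when $d=2s$. Furthermore $\omega_0^\lambda(R)=\omega_0(\lambda R)$.

\begin{lem}\label{local}
For each $t>0$, $U^\lambda(t)-U_*(t)\to0$ locally uniformly as $\lambda\to\infty$.
\end{lem}

\begin{proof}
By \eqref{conv}, $u^\lambda(\tau)\to u_*(\tau)$ uniformly for each $\tau>0$. By \eqref{mL} and dominated convergence, $w^\lambda(t)\to w_*(t)$ in $\LL$. By \eqref{GL} and dominated convergence,
\[
\|Z_0^\lambda\|_\LL\le\int_{\R^d}\|G(\cdot-y/\lambda)-G\|_\LL\,u_0(y)\dy\to0\,.
\]
So $U^\lambda(t)-U_*(t)$ tends to zero in $\LL$, and its fractional Laplacian tends to zero uniformly. We conclude by (K3).
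\end{proof}

\section{Comparison principles for potentials}\label{sec:comp}

\subsection{Auxiliary results}

Let $\Omega$ be either $\R^d$ or the complement of a closed ball, and let $0\le t_1<t_2$. Consider a function $W$ such that $U-W$ is continuous in $\R^d\times[t_1,t_2]$ and vanishes as $|x|\to\infty$, uniformly in $t$. Assume that $W$ is differentiable in time in $\Omega\times(t_1,t_2]$. We call $W$ a \emph{supersolution} in $\Omega$ if there is a continuous function $v\ge0$ on $\Omega\times(t_1,t_2]$ such that, for each $t$,
\[
\fl W\ge v\quad\text{in }\mathcal D'(\Omega)\,,\qquad \partial_tW+v^m\ge0\quad\text{in }\Omega\,.
\]
\emph{Subsolutions} are defined by reversing these two inequalities.

\begin{lem}\label{comparison}
Let $W$ be a supersolution in $\Omega$. If $U\le W$ at $t=t_1$ and outside $\Omega$, then $U\le W$ in $\R^d\times[t_1,t_2]$. The symmetric statement holds for subsolutions.
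\end{lem}

\begin{proof}
Let $D:=U-W$. If the claim fails, then for some $\delta>0$ the function $D-\delta(t-t_1)$ attains a positive maximum at a time $\bar t>t_1$. Let $\rho_n$ be standard mollifiers and let $x_n$ be a maximum point of $D(\bar t)*\rho_n$. A subsequence of $\{x_n\}$ converges to a maximum point $\bar x$ of $D(\bar t)$, and $\bar x\in\Omega$. Since
\[
0\le\fl\big(D(\bar t)*\rho_n\big)(x_n)\le\big((u-v)(\bar t)*\rho_n\big)(x_n)\,,
\]
we get $u\ge v$ at $(\bar x,\bar t)$. At this point $\delta\le\partial_tD\le v^m-u^m\le0$, a contradiction. Subsolutions are treated in the same way.
\end{proof}

The next lemma says that $V$ is an approximate solution. It is proved in Appendix \ref{app2}.

\begin{lem}\label{approx}
There is $C_0=C_0(d,s,m,\chi)$ such that, for all $t>0$,
\begin{equation}\label{Pest}
|\fl P|\le C_0\,\omega_0(t^\beta)\,u_*\,,\qquad|\partial_tP|\le C_0\,\omega_0(t^\beta)\,u_*^m\,.
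\end{equation}
Moreover, $|Z_0(x)|\le C_K\,\omega_0(R)\,R^{2s-d}$ for $2R\le|x|\le KR$, with $C_K$ independent of $u_0$.
\end{lem}

To start the comparison we need $U$ and $V$ to be ordered at some initial times.

\begin{lem}\label{start}
There is $\theta_0\in(0,1)$ such that, for all large $T$,
\[
V(T)\le U(0)\qquad\text{and}\qquad U\big((1+\theta_0)T\big)\le V(\theta_0T)\qquad\text{in }\R^d\,.
\]
\end{lem}

\begin{proof}
By scaling it suffices to prove the inequalities with $T=1$ for $u^\lambda$, when $\lambda$ is large. We drop the superscript, and $o(1)$ refers to $\lambda\to\infty$. By Lemmas \ref{local} and \ref{approx}, for fixed $t,\theta>0$,
\begin{equation}\label{inner}
U(t)-V(\theta)=\int_t^\theta u_*^m\dtau+o(1)\qquad\text{uniformly in }\overline B_4\,.
\end{equation}
Hence $U(0)\ge U(1/2)\ge V(1)$ in $\overline B_4$. Outside $B_4$ we have $U(0)-V(1)=w_*(1)\ge0$ by \eqref{diff}. This is the first inequality.

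For the second one, put
\[
\hat w(x,\theta):=(1-\chi(x))\,w_*(x,\theta)+K\,\|\chi w_*(\theta)\|_1\,\chi(x)\,.
\]
If $|x|>4$ and $|y|\le3$, then $|x-y|\asymp|x|$. So we can fix $K$ so large that, for $|x|>4$,
\[
-\fl(\hat w-w_*)(x)=c_{d,s}\int_{B_3}\frac{\big(K\|\chi w_*\|_1-w_*(y)\big)\chi(y)}{|x-y|^{d+2s}}\dy\ge0\,.
\]
It follows that $W(t):=G*u_0-\hat w(t-1)$, for $t\ge1$, is a supersolution in $\{|x|>4\}$, with $v=u_*(t-1)$.

Clearly $U(1)\le W(1)$. By \eqref{conv}, $w(1)\ge\int_{1/2}^1u^m\dtau\ge c$ in $\overline B_4$, with $c$ independent of $\lambda$ large. On the other hand $\hat w(\theta)\to0$ uniformly as $\theta\to0$. Thus there is $\theta_0\in(0,1)$, independent of $\lambda$, such that $U\le W$ in $\overline B_4\times[1,1+\theta_0]$. Lemma \ref{comparison} yields $w(1+\theta_0)\ge w_*(\theta_0)$ for $|x|>4$. By \eqref{diff} this means $U(1+\theta_0)\le V(\theta_0)$ for $|x|>4$. In $\overline B_4$ the same inequality follows from \eqref{inner}.
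\end{proof}

\subsection{Proof of Proposition \ref{pot}: changing the speed of time}

Since $\omega$ is nonincreasing and vanishes at infinity, for $t\ge2$ we have
\begin{equation}\label{epsprop}
\omega(t)\le2\eps(t)\,,\qquad\eps(2t)\asymp\eps(t)\,,\qquad t\,\eps'(t)\ge-\eps(t)\,,\qquad\lim_{t\to\infty}\eps(t)=0\,.
\end{equation}

\begin{proof}[Proof of Proposition \ref{pot}]
By Lemma \ref{approx}, for $\theta\ge1$,
\begin{equation}\label{Vest}
|\fl V(\theta)-u_*(\theta)|\le C_0\,\omega(\theta)\,u_*(\theta)\,,\qquad|\partial_\theta V(\theta)+u_*^m(\theta)|\le C_0\,\omega(\theta)\,u_*^m(\theta)\,.
\end{equation}
Choose $C_1\ge C_0$ such that, for all small $a\ge0$,
\[
(1-C_1a)(1+C_0a)\le(1-C_0a)^m\,,\qquad(1+C_1a)(1-C_0a)\ge(1+C_0a)^m\,.
\]
Fix $T$ as in Lemma \ref{start}, so large that $\theta_0T\ge1$, that $C_1\omega(\theta_0T)\le1/2$, and that these inequalities hold for $a\le\omega(\theta_0T)$. Let $\theta_\pm$ solve
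\[
\theta_\pm'=1\pm C_1\,\omega(\theta_\pm)\,,\qquad\theta_+(0)=T\,,\qquad\theta_-\big((1+\theta_0)T\big)=\theta_0T\,.
\]
By \eqref{Vest}, $V(\theta_-(t))$ is a supersolution and $V(\theta_+(t))$ is a subsolution in $\R^d$, with $v=(1\mp C_0\omega(\theta_\mp))\,u_*(\theta_\mp)$ respectively. Lemmas \ref{comparison} and \ref{start} give
\[
V(\theta_+(t))\le U(t)\le V(\theta_-(t))\qquad\text{for } t\ge2T\,.
\]
As $1/2\le\theta_\pm'\le3/2$, we have $\theta_\pm\asymp t$ and
\[
|\theta_\pm(t)-t|\le C+2C_1\int_1^{\theta_\pm(t)}\omega\dtau\le C\,t\,\eps(t)\,.
\]
Finally, $|\partial_\theta V(\theta)|\le Cu_*^m(t)$ for $\theta$ between $t$ and $\theta_\pm(t)$, by \eqref{Vest} and Lemma \ref{profile}. The claim follows.
\end{proof}

\section{Upper and lower bounds: proofs}

Throughout this section $z:=u-u_*$ and $q:=u^m-u_*^m$.

\subsection{The relative error}\label{sec:up}

\begin{proof}[Proof of Theorem \ref{upper}]
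\emph{Step 1: $u$ is comparable to $u_*$.} Let $I$ be either $(t/2,t)$ or $(t,2t)$. By Proposition \ref{pot}, \eqref{Vest} and \eqref{epsprop}, for large $t$,
\[
\int_Iu^m\dtau=\int_Iu_*^m\dtau+O\big(t\,\eps(t)\,u_*^m(t)\big)\asymp t\,u_*^m(t)\qquad\text{in }\R^d\,.
\]
By the monotonicity in (K1), $u(t)\le Cu(\tau)$ for $\tau$ in one of the two intervals, and $u(t)\ge cu(\tau)$ for $\tau$ in the other. So there is $t_0$ such that Proposition \ref{pot} holds for $t\ge t_0$ and
\begin{equation}\label{ghp}
u\asymp u_*\qquad\text{in }\R^d\times[t_0,\infty)\,.
\end{equation}
Consequently $q=az$ with $a\asymp u_*^{m-1}$. Let $\mathcal P:=\partial_t+mu^{m-1}\fl$. Then $\mathcal Pu^m=0$, and
\[
\mathcal Pq=-\mathcal Pu_*^m=m\,(u^{m-1}-u_*^{m-1})\,\partial_tu_*\,.
\]
By \eqref{pa} and \eqref{ghp},
\begin{equation}\label{lin}
|\mathcal Pq|\le\frac{C_2}t\,|q|\,,\qquad|\mathcal Pu_*^m|\le\frac{C_2}t\,u_*^m\qquad\text{for } t\ge t_0\,.
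\end{equation}

\emph{Step 2: local averages of $z$.} Fix $\phi\in C_c^\infty(B_1)$ with $\phi\ge0$ and $\int\phi=1$. Given $(x,t)$ with $t\ge t_0$ and a parameter $\Lambda\ge1$, put
\[
r^{2s}:=\frac{t\,u_*^{m-1}(x,t)}\Lambda\,,\qquad\phi_r(y):=r^{-d}\phi\left(\frac{y-x}r\right).
\]
By \eqref{pb}, $r\le\ell(x,t)/2$ if $\Lambda$ is large, so $u_*(\cdot,t)\asymp u_*(x,t)$ in $B_r(x)$. We have $z=\fl P+\fl(U-V)$ and $|\fl\phi_r(y)|\le C(r+|x-y|)^{-d-2s}$. Hence \eqref{Pest}, Proposition \ref{pot} and \eqref{pc} give
\begin{equation}\label{avg}
\left|\int z\,\phi_r\dy\right|\le C\,\omega\,u_*+C\,t\,\eps\left(\frac{u_*^m}{r^{2s}}+\frac{u_*}t\right)\le C\Lambda\,\eps\,u_*\,.
\end{equation}
Here $u_*$ is evaluated at $(x,t)$. In this proof $c$ and $C$ do not depend on $\Lambda$, nor on the parameters $A_1,\delta$ below.

\emph{Step 3: the touching argument.} For $A_1$ large and $\delta>0$ consider, with either sign,
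\[
E:=A_1\,\eps(t)\,u_*^m+\delta\,t^{C_2}\mp q\,.
\]
By \eqref{ghp}, $E(t_0)>0$ if $A_1$ is large. Also $E>0$ for large $|x|$, locally uniformly in time. Suppose that $E$ vanishes for the first time at a point $(x,t)$. There $\partial_tE\le0$ and $|q|=A_1\eps u_*^m+\delta t^{C_2}$. By \eqref{lin} and \eqref{epsprop},
\begin{equation}\label{PE}
\mathcal PE(x,t)\ge-(1+2C_2)\,A_1\,\frac{\eps\,u_*^m}t\,.
\end{equation}

On the other hand $E(\cdot,t)\ge0$. In $B_r(x)$ we have $a\asymp u_*^{m-1}(x,t)$ and $E/a\ge cA_1\eps\,u_*(x,t)\mp z$. Using \eqref{avg} we find
\begin{align*}
-\fl E(x,t)&=c_{d,s}\int_{\R^d}\frac{E(y,t)}{|x-y|^{d+2s}}\dy\ge\frac{c\,u_*^{m-1}}{r^{2s}}\int\frac Ea\,\phi_r\dy\\
&\ge\frac{c\,\Lambda}t\,(cA_1-C\Lambda)\,\eps\,u_*\,.
\end{align*}
If $A_1\ge2C\Lambda/c$, this and \eqref{ghp} yield
\[
\mathcal PE(x,t)\le-c\,\Lambda A_1\,\frac{\eps\,u_*^m}t\,.
\]
Choosing first $\Lambda$ and then $A_1$ large, we contradict \eqref{PE}. So $E>0$ for all $t\ge t_0$. Letting $\delta\to0$ we obtain $|q|\le A_1\eps\,u_*^m$, that is $|z|\le C\eps\,u_*$.
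\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
(i) We have $\omega_0(R)\le CR^{-\kappa}\log R$ for $R\ge2$. When $\kappa>1$ we use here that $\int_{B_R}y\,u_0=-\int_{B_R^c}y\,u_0$. Moreover $\kappa\beta>1$ for $m<1$, because $\kappa\beta$ equals either $2s\beta$ or $1/(1-m)$. So $\omega$ can be taken integrable, and $\eps(t)\asymp1/t$. If $m\neq m_1$, then $u_0=F$ is admissible by (K2). Its solution $u_*(t+1)$ satisfies $t\,\|u_*(t+1)-u_*(t)\|_1\to\|\partial_tu_*(1)\|_1>0$.

(ii) Let $\bar x:=\int x\,u_0\dx$. The datum $u_0(\cdot+\bar x)$ is centred, so for it $\omega_0(R)\le CR^{-2}$ when $R\ge1$. Theorem \ref{upper} shows that $u(x,t)=(1+O(e(t)))\,u_*(x-\bar x,t)$, with $e$ given by the formula in Theorem \ref{exact}. By \eqref{pa}, $u_*(x-\bar x,t)=(1+O(t^{-\beta}))\,u_*(x,t)$, and
\[
t^\beta\,\|u_*(\cdot-\bar x,t)-u_*(t)\|_1\to\|\bar x\cdot\nabla F\|_1\,.
\]
It remains to note that $e(t)=O(t^{-\min\{1,\beta\}})$, and that $e(t)=o(t^{-\beta})$ if $\beta<1$.
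\end{proof}

\subsection{The exact rate}\label{sec:low}

\begin{proof}[Proof of Theorem \ref{exact}]
We can take $\omega(t)=Ct^{-2\beta}$. Then
\[
\eps(t)\asymp e(t)\asymp\frac1t\int_1^t\tau^{-2\beta}\dtau\qquad\text{for } t\ge2\,,
\]
and the upper bound is Theorem \ref{upper}. The middle inequality holds because $u_*$ has unit mass. We prove the lower bound. Let $\sigma:=\operatorname{sign}(m-1)$. Since $m>m_1$, we have $F\asymp(1+|x|)^{-d-2s}$ and $F^m\in L^1(\R^d)$. Hence $\|w_*(t)\|_1=Ct^{2s\beta}$.

\emph{Step 1: the Jensen defect.} Put
\[
\tilde u:=u_**u_0\,,\qquad\tilde U:=G*u_0-w_**u_0\,,\qquad j:=\sigma\,\big(u_*^m*u_0-\tilde u^m\big)\,,
\]
with convolutions in space. Then $\fl\tilde U=\tilde u$, $\partial_t\tilde U=-u_*^m*u_0$ and $\tilde U(0)=U(0)$. Jensen's inequality gives $j\ge0$.

For large $t$ we have $u_*(x-y,t)\asymp u_*(x,t)$ for all $x\in\R^d$ and $y\in\operatorname{supp}u_0$. So $\tilde u\asymp u_*$ and $u_*^m*u_0\asymp u_*^m$. By Taylor's formula for the $m$-th power,
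\[
j(x,t)\ge c\,u_*^{m-2}(x,t)\int\big(u_*(x-y,t)-\tilde u(x,t)\big)^2u_0(y)\dy\,.
\]
Fix a closed ball $S$ on which $\nabla F\neq0$. Uniformly for $x\in t^\beta S$ and $y\in\operatorname{supp}u_0$,
\[
u_*(x-y,t)-\tilde u(x,t)=-t^{-(d+1)\beta}\big(\nabla F(xt^{-\beta})\cdot y+o(1)\big)\qquad\text{as } t\to\infty\,.
\]
The covariance matrix of $u_0$ is positive definite. Thus there is $t_0\ge1$ such that the above comparisons hold for $t\ge t_0$ and
\begin{equation}\label{jensen}
j\ge c\,t^{-2\beta}u_*^m\qquad\text{for } x\in t^\beta S\,,\ t\ge t_0\,.
\end{equation}

\emph{Step 2: the defect produces a time lag.} Take a smooth function $b\ge0$, $b\not\equiv0$, supported in the interior of $S$. Then
\begin{equation}\label{bump}
|\fl b|\le CF\quad\text{in }\R^d\,,\qquad\fl b\le-cF\quad\text{outside } S\,.
\end{equation}
Let $\xi$ be smooth and nondecreasing, with $\xi=0$ on $[0,1]$ and $\xi=1$ on $[2,\infty)$. For a small $\eta_0>0$ put
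\[
\eta(t):=\eta_0\,t^{-2\beta}\,\xi(t/t_0)\,,\qquad\tilde V:=\tilde U+\sigma\,\eta(t)\,t^{(2s-d)\beta}\,b(xt^{-\beta})\,.
\]
The function $\tilde v:=\fl\tilde V=\tilde u+\sigma\eta\,t^{-d\beta}(\fl b)(xt^{-\beta})$ is positive if $\eta_0$ is small. We claim that, for a suitable $c_1>0$,
\begin{equation}\label{claim}
N:=\sigma\big[(1-\sigma c_1\eta)\,\partial_t\tilde V+\tilde v^m\big]\le0\qquad\text{in }\R^d\times\R^+\,.
\end{equation}
For $t\le t_0$ we have $N=-j\le0$. For $t>t_0$ and $x\notin t^\beta S$, \eqref{bump} gives
\[
N=-j+c_1\eta\,(u_*^m*u_0)+\sigma(\tilde v^m-\tilde u^m)\le(Cc_1-c)\,\eta\,u_*^m\,.
\]
This is nonpositive if $c_1$ is small, independently of $\eta_0$. For $t>t_0$ and $x\in t^\beta S$ we have $N\le-j+C\eta_0\,t^{-2\beta}u_*^m$. By \eqref{jensen} this is nonpositive if $\eta_0$ is small. So \eqref{claim} holds.

Let $\theta'=1-\sigma c_1\eta(\theta)$ with $\theta(0)=0$. Then $\theta(t)/t\to1$ and $\sigma(t-\theta(t))\asymp t\,e(t)$ for large $t$. By \eqref{claim}, $\tilde V(\theta(t))$ is a subsolution in $\R^d$ if $m>1$, and a supersolution if $m<1$. It is continuous up to $t=0$, because $\|w_*(t)*u_0\|_\infty\le Ct^{2s\beta}$. Lemma \ref{comparison} and $b\ge0$ give $\sigma\big(U(t)-\tilde U(\theta(t))\big)\ge0$. Since $\partial_t\tilde U\asymp-u_*^m$, we conclude that
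\begin{equation}\label{lag}
\sigma\,(U-\tilde U)\ge c\,t\,e(t)\,u_*^m\qquad\text{in }\R^d\,,\ \text{for large } t\,.
\end{equation}

\emph{Step 3: the lag is seen by $Z:=U-U_*$.} Let $L\ge1$, $R:=Lt^\beta$ and $\chi_R:=\chi(\cdot/R)$. By \eqref{lag},
\[
\sigma\int(U-\tilde U)\,\chi_R\dx\ge c\,t^{2s\beta}e(t)\,,
\]
with $c$ independent of $L$. Next, $\tilde U-U_*=Z_0-(w_**u_0-w_*)$. The second derivatives of $G*\chi_R$ in $B_R$ are $O(R^{2s-2})$, and those of $\chi_R$ are $O(R^{-2})$. As $u_0$ is centred and compactly supported, Taylor's formula gives
\[
\left|\int(\tilde U-U_*)\,\chi_R\dx\right|\le CR^{2s-2}+CR^{-2}\|w_*(t)\|_1\le CL^{2s-2}\,t^{2s\beta}\,t^{-2\beta}\,.
\]
We have $t^{-2\beta}\le Ce(t)$ and $s<1$. So we can fix $L$ so large that
\begin{equation}\label{Zlow}
\left|\int Z(t)\,\chi_R\dx\right|\ge c_2\,t^{2s\beta}e(t)\qquad\text{for large } t\,.
\end{equation}

\emph{Step 4: conclusion.} Let $K\ge2$ satisfy $2K^\beta\ge3L$. Since $\partial_tZ=-q$, we have $Z(t)=Z(Kt)+\int_t^{Kt}q\dtau$. In $B_{3R}$ we have $P(Kt)=0$, so Proposition \ref{pot} gives
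\[
\left|\int Z(Kt)\,\chi_R\dx\right|\le CR^d(Kt)^{1-md\beta}e(Kt)\le CL^d\,K^{(2s-d)\beta-\min\{1,2\beta\}}(1+\log K)\,t^{2s\beta}e(t)\,.
\]
The exponent of $K$ equals $\max\{-md\beta,(2s-d-2)\beta\}<0$. Fix $K$ so large that the right-hand side is at most $\frac12c_2\,t^{2s\beta}e(t)$.

By \eqref{ghp}, $|q|\le Ct^{-d(m-1)\beta}|z|$ in $B_{3R}\times(t,Kt)$, where $C$ now depends on $K$ and $L$. Since $\|z\|_1$ does not increase, \eqref{Zlow} yields
\[
\tfrac12\,c_2\,t^{2s\beta}e(t)\le\int_t^{Kt}\!\!\int|q|\,\chi_R\dx\dtau\le C\,t^{2s\beta}\,\|z(t)\|_1\,.\qedhere
\]
\end{proof}

\subsection{Final comments and open problems}

\begin{enumerate}
\item The constants are not explicit, because Lemma \ref{start} uses the qualitative result \eqref{conv}. This is the only place where \eqref{conv} enters.

\item The data must obey a pointwise tail bound, which is natural for the relative error. We do not prove $L^1$ rates under moment conditions alone.

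\item For $m\le m_1$ we prove the rate $1/t$, but not a lower bound for compactly supported data. The second inequality in \eqref{bump} fails in this range, and such data may converge faster.

\item Theorem \ref{exact} applies to radial data too. The restriction $s<1$ is used in Step 3 of its proof. For $s=1$ the function $Z_0$ of a radial datum vanishes outside a ball, so the far field that causes the rate $t^{-2\beta}$ is absent.

\item For $m\le m_c$ there is no Barenblatt solution of finite mass, and our method says nothing about the behaviour near extinction.
\end{enumerate}

\appendix
\section{Proofs of technical lemmas}\label{app}

\subsection{Proof of Lemma \ref{profile}}\label{app1}

We use two interior estimates for smooth solutions of $\zeta_t+a(x,t)\fl\zeta=f$ in a cylinder $Q=B\times I$, where $a$ is bounded above and below by positive constants. Let $Q'\Subset Q$. By \cite{SS} there is $\gamma>0$ such that
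\begin{equation}\label{KS}
\|\zeta\|_{C^\gamma(Q')}\le C\big(\|\zeta\|_{L^\infty(\R^d\times I)}+\|f\|_{L^\infty(Q)}\big)\,.
\end{equation}
If in addition $a\in C^\gamma(Q)$, the Schauder estimate \cite{DZ} gives
\begin{equation}\label{Sch}
\|\zeta_t\|_{L^\infty(Q')}\le C\big(\|\zeta\|_{C^\gamma(\R^d\times I)}+\|f\|_{C^\gamma(Q)}\big)\,,
\end{equation}
where $C$ depends also on $\|a\|_{C^\gamma(Q)}$.

\begin{proof}[Proof of Lemma \ref{profile}]
By scaling we take $t=1$. Then
\begin{equation}\label{ss}
\partial_tu_*(\cdot,1)=-\beta\,(dF+x\cdot\nabla F)=-\fl F^m\,.
\end{equation}
Since $F$ is smooth, positive and radial, \eqref{pa} is equivalent to $|x\cdot\nabla F|\le CF$.

Suppose we know that $F(x/2)\le CF(x)$. Then the part of the integral in \eqref{pc} where $|y|\ge|x|/2$ is at most $Cr^{-2s}F^m(x)$. If $|x|\le2$, the same bound holds for the whole integral. So \eqref{pc} reduces to
\begin{equation}\label{tail}
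|x|^{-d-2s}\int_{B_{|x|/2}}F^m\dy\le CF(x)\qquad\text{for }|x|\ge2\,.
\end{equation}

\emph{The case $m<1$.} By (K1), $\partial_tu_*(\cdot,1)\le F/(1-m)$. With \eqref{ss} this gives
\[
0\le-x\cdot\nabla F\le\frac{2s}{1-m}\,F\,.
\]
This proves \eqref{pa}, the bound $F(x/2)\le CF(x)$, and $F\ge c(1+|x|)^{-2s/(1-m)}$. The last bound is the first inequality in \eqref{pb}.

Let $|x|\ge2$. Test \eqref{ss} with the function $\phi_r$ of Subsection \ref{sec:up}, now with $r=|x|/4$. We have $-\fl\phi_r\ge c|x|^{-d-2s}$ in $B_{|x|/2}$, and $\|\fl\phi_r\|_1\le C|x|^{-2s}$. Therefore
\[
c\,|x|^{-d-2s}\int_{B_{|x|/2}}F^m\dy\le\int\partial_tu_*(y,1)\,\phi_r(y)\dy+C|x|^{-2s}F^m(x)\le CF(x)\,.
\]
This is \eqref{tail}. It also gives $F\ge c(1+|x|)^{-d-2s}$, which completes \eqref{pb}.

\emph{The case $m>1$.} Here $F\asymp(1+|x|)^{-d-2s}$ by (K2). So \eqref{pb}, \eqref{tail} and \eqref{pc} are immediate, and only \eqref{pa} needs a proof. Fix $x_0$ and put
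\[
r^{2s}:=F^{m-1}(x_0)\le C\,,\qquad\zeta(x,t):=\frac{u_*^m(x_0+rx,t)}{F^m(x_0)}\,.
\]
Then $\zeta_t+m\,\zeta^{1-1/m}\fl\zeta=0$. Uniformly in $x_0$, we have $\zeta\asymp1$ in $B_{24}\times(1/8,8)$, and $\|\zeta(t)\|_\LL\le C$ for $t\in(1/8,8)$ by \eqref{pc}.

The function $\chi(x/8)\zeta$ solves the same linear equation in $B_8\times(1/8,8)$, with a bounded right-hand side coming from the tail. By \eqref{KS}, $\zeta$ is bounded in $C^\gamma(B_4\times(1/4,4))$. As $x_0$ is arbitrary, it follows that
\[
|u_*^m(y,t)-u_*^m(y,t')|\le C\,|t-t'|^\gamma F^m(y)\qquad\text{for all } y\in\R^d\,,\ t,t'\in(1/4,4)\,.
\]
Thus $t\mapsto\zeta(t)$ is uniformly H\"older continuous with values in $\LL$. Consequently $\chi\zeta$ solves the equation in $B_1\times(1/4,4)$ with the right-hand side $-m\,\zeta^{1-1/m}\fl((1-\chi)\zeta)$, which is bounded in $C^\gamma$. By \eqref{Sch}, $|\zeta_t(0,1)|\le C$. This means $|\partial_tu_*(x_0,1)|\le CF(x_0)$, and \eqref{pa} follows from \eqref{ss}.
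\end{proof}

\subsection{Proof of Lemma \ref{approx}}\label{app2}

\begin{proof}[Proof of Lemma \ref{approx}]
By scaling we take $t=R=1$, and we write $\omega_0=\omega_0(1)$. Let $f$ be equal to $u_0$ outside $B_1$ and to zero in $B_1$. Then $f\le C\omega_0(1+|y|)^{-d-\kappa}$ and $\mu:=\int f\le C\omega_0$. We split
\[
Z_0=Z_1-\mu\,G+h\,,\qquad Z_1(x):=\int_{B_1}\big[G(x-y)-G(x)\big]u_0(y)\dy\,,\qquad h:=G*f\,.
\]
By \eqref{GL} and (K3), $\|h\|_\LL+\|h\|_{C^\gamma(B_K)}\le C_K\omega_0$ for every $K$. Here we fix $\gamma\in((2s-1)_+,\min\{1,2s\})$. By Taylor's formula, $|Z_1|\le C_K\omega_0$ for $2\le|x|\le K$. This proves the bound on $Z_0$. It also proves the second inequality in \eqref{Pest}, because $\partial_tP(\cdot,1)=\beta\,(x\cdot\nabla\chi)\,Z_0$ is supported in $\{2\le|x|\le3\}$.

For $|y|\le1$ let $\pi(\cdot,y):=\fl\big[(1-\chi)\,G(\cdot-y)\big]$, a smooth function of $(x,y)$. For $|x|\ge4$ we have
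\[
\pi(x,y)=-\fl\big[\chi\,G(\cdot-y)\big](x)=c_{d,s}\int_{\R^d}\frac{G(x')\,\chi(x'+y)}{|x-x'-y|^{d+2s}}\dx'\,.
\]
So $\pi$ and its first two derivatives in $y$ are bounded by $C(1+|x|)^{-d-2s}$. By Taylor's formula again,
\begin{align*}
\big|\fl\big[(1-\chi)(Z_1-\mu G)\big](x)\big|&=\left|\int_{B_1}\big[\pi(x,y)-\pi(x,0)\big]u_0(y)\dy-\mu\,\pi(x,0)\right|\\
&\le C\omega_0\,(1+|x|)^{-d-2s}\,.
\end{align*}

It remains to consider $h$. For $|x|\ge4$,
\[
\fl\big[(1-\chi)h\big]=f-\fl(\chi h)=f+O\big(\omega_0|x|^{-d-2s}\big)\,.
\]
For $|x|<5$ we use the product rule
\[
\fl\big[(1-\chi)h\big]=(1-\chi)f-h\,\fl\chi+c_{d,s}\int_{\R^d}\frac{[\chi(x)-\chi(y)]\,[h(x)-h(y)]}{|x-y|^{d+2s}}\dy\,.
\]
Its right-hand side is $O(\omega_0)$, since $1+\gamma>2s$. Altogether, as $\kappa\le2s$,
\[
|\fl P(\cdot,1)|\le C\omega_0\,(1+|x|)^{-d-\kappa}\,,
\]
and the first inequality in \eqref{Pest} follows from \eqref{pb}.
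\end{proof}

\end{document}
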